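# Invariant Gibbs measures for the three-dimensional wave equation with a Hartree nonlinearity of negative order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the Gibbs measure and a global invariant flow for the three-dimensional wave equation with a Hartree nonlinearity of order $-1/2<\beta<0$. Earlier results require $\beta\geq0$, and ours covers the rest of the probabilistically subcritical range. We also prove that the threshold $-1/2$ is sharp. The argument combines a transport of the Gibbs measure to a Gaussian measure with an induction on scales for the analyticity radius of the flow.

## The problem

Let $g>0$. We consider

$$-\partial_t^2u-u+\Delta u=g:\!(V*u^2)u\!:+\,\infty\cdot u\quad\text{on }\mathbb R\times\mathbb T^3,\qquad \widehat V(n)=\langle n\rangle^{-\beta}.\tag{a}$$

For $0<\beta<3$, the potential has the singularity $|y|^{-(3-\beta)}$. The case $\beta=0$ is the cubic wave equation. For $\beta<0$, convolution with $V$ loses $|\beta|$ derivatives.

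**Main result (formal version).** *Let $-1/2<\beta<0$. For every $g>0$, the Gibbs measure of (a) exists, and (a) has a global flow which preserves it. The measure does not exist if $\beta<-1/2$, or if $\beta=-1/2$ and $g$ is large.*

## 1. Introduction

Since Bourgain's work [Bo], invariant measures have been the main route to global solutions of dispersive equations at low regularity. For (a), the history is as follows.

| Order of the potential | Global dynamics and invariance |
|---|---|
| $\beta>1$ | Oh, Okamoto, Tolomeo [OOT] |
| $\beta>0$ | Bringmann [B1, B2] |
| $\beta=0$ | Bringmann, Deng, Nahmod, Yue [BDNY] |
| $-1/2<\beta<0$ | This paper |

Cubic equations with stronger dispersion are treated in [LTW, L].

The probabilistic scaling of Deng, Nahmod, and Yue [DNY] gives the critical regularity $-(2+\beta)/3$ for (a), see [B2, Figure 2]. This lies below the regularity $-1/2$ of the Gibbs measure exactly when $\beta>-1/2$. The proofs in [B2, BDNY] use the para-controlled approach of [GKO] and estimate a list of stochastic objects one by one. Such a list is expected to grow without bound as $\beta\downarrow-1/2$. We estimate the generator of the dynamics instead.

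### 1.1. Main results and methods

Let $\omega=(1-\Delta)^{1/2}$. Fix a smooth, radial, nonincreasing function $\rho$ which equals $1$ on $\{|\xi|\le1/2\}$ and $0$ on $\{|\xi|\ge1\}$. Let $\rho_s$ be the multiplier $\rho(n/s)$, and set

$$C_s=\rho_s^2\omega^{-2},\qquad a_s=\sum_kC_s(k),\qquad \mathcal M_s(n)=\sum_k\widehat V(n+k)C_s(k).$$

As in [B2], the Wick-ordered potential energy is, up to a constant,

$$U^1_s(\phi)=g\Big(\tfrac14\langle\phi^2,V*\phi^2\rangle-\tfrac12a_s\|\phi\|_2^2-\langle\phi,\mathcal M_s\phi\rangle\Big).$$

As in [BDNY], we add a scalar mass counterterm. For dyadic $N$, let

$$U_N(\phi)=U_N^1(\phi)+\tfrac12m_N\|\phi\|_2^2.\tag{1.1}$$

The truncated equation is

$$(-\partial_t^2-1+\Delta)u=\rho_N\Big[g\big((V*\phi^2)\phi-a_N\phi-2\mathcal M_N\phi\big)+m_N\phi\Big],\qquad\phi=\rho_Nu.\tag{1.2}$$

Its flow $\Phi_N[t]$ is global by energy conservation. Let $\gamma$ be the Gaussian free field and let $d\mu_N=Z_N^{-1}e^{-U_N(\rho_Nu)}d\gamma$. By Liouville's theorem, $\Phi_N$ preserves the product $\mu_N^\otimes$ of $\mu_N$ and white noise. We write $\mathscr H=H^{-1/2-\kappa}\times H^{-3/2-\kappa}$, where $\kappa>0$.

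**Theorem 1.1 (Gibbs measures).** *Let $-1/2<\beta<0$ and $g>0$. There are constants $m_N=O(N^{-2\beta+})$ such that $\mu_N^\otimes$ converges weakly on $\mathscr H$ to a probability measure $\mu^\otimes$. Its first marginal $\mu$ is non-Gaussian and singular with respect to $\gamma$.*

**Theorem 1.2 (Global well-posedness and invariance).** *In the setting of Theorem 1.1, there is a Borel map $\mathbf u\mapsto\Phi[\cdot]\mathbf u$ from $\mathscr H$ to $C(\mathbb R;\mathscr H)$ with the following properties.*

1. *(Convergence) Let $\mathbf u_N$ be any random data with laws $\mu_N^\otimes$ which converge in probability to $\mathbf u$. Then, for every $T$,*
$$\sup_{|t|\le T}\|\Phi_N[t]\mathbf u_N-\Phi[t]\mathbf u\|_{\mathscr H}\to0\quad\text{in probability.}$$
2. *(Invariance) $\Phi[t]_\#\mu^\otimes=\mu^\otimes$ for all $t$.*
3. *(Group property) For each $t'$, almost every $\mathbf u$ satisfies $\Phi[t]\Phi[t']\mathbf u=\Phi[t+t']\mathbf u$ for all $t$.*

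**Theorem 1.3 (Sharpness).** *Let $\beta<-1/2$ and $g>0$, or let $\beta=-1/2$ and $g$ be sufficiently large. Let $\kappa<1/4$. For every choice of $m_N=o(N^{1-\beta})$, the $\mu_N^\otimes$-measure of each bounded subset of $\mathscr H$ tends to zero.*

**Remark 1.4.** Data as in (1) exist by Skorokhod's theorem, so (1) determines $\Phi$ almost everywhere. The same theorem gives a coupling in which both the data and the solutions converge almost surely.

This mode of approximation differs from [B2, BDNY], where all truncated equations start from one sample of $\mu^\otimes$. We do not prove that version for $\beta<0$. On the other hand, we obtain the group property, which is not obtained in [B2]. The case $\beta=-1/2$ with small $g$ remains open.

The proof has three ingredients.

*Gaussian coordinates.* We solve Polchinski's equation [P] to finite order, by the induction of [KKS], and use the solution to transport $\mu_N$ to a nearly Gaussian measure. Renormalization is viewed as a change of variables in [W] and as a transport map in [Sh]. Approximate flow equations are combined with coercivity in [DGR]. Our coercive estimate is a weighted integration by parts.

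*A bound for the generator.* In the new coordinates, the generator is antisymmetric, and its terms of order at least two in $g$ are bounded without any dispersion. Only one explicit term needs a counting estimate. Fock space bounds for generators appear in [GP], and Young integration for dispersive equations in [CG].

*An induction on scales.* The generator bound loses derivatives with respect to the initial data. We recover them, in the spirit of Nash and Moser, by showing that the flow at scale $M$ is analytic with radius $M^{-\zeta}$ in a Hilbert–Schmidt sense. This is the main new step.

### 1.2. Overview

Sections 2 and 3 contain the local and global theory. They rely on the tools in Section 4 and on estimates which are proved in Sections 5–7. Theorems 1.1 and 1.3 are proved in Section 8. Sections 4–8 do not use any result about the dynamics.

### 1.3. Notation

We write $\alpha=-\beta$ and assume $0<\alpha<1/2$ until the proof of Theorem 1.3. Set
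$$\nu_0=\frac32-\frac{9}{16-8\alpha}.$$
Then $3/4<\nu_0<1-\alpha/2$, where the second inequality is equivalent to $(\alpha-1/2)^2>0$. We fix
$$\nu\in(\nu_0,1-\tfrac\alpha2),\qquad\eta=2-\alpha-2\nu\in(0,\tfrac12-\alpha),\qquad j_*\ge110/\eta.$$
We may assume $\kappa\le\eta/100$. An exponent $a+$ stands for $a+\delta$ with any $\delta>0$. Constants never depend on $N$.

The torus has measure one, and $\langle\cdot,\cdot\rangle$ is the $L^2$ pairing. Let $\Pi_s$ be the projection onto $\{|n|\le s\}$ and $\mathcal F_s$ its range. A dot on $\rho_s$ or $C_s$ means $\partial_s$. We fix an even integer $q_0\ge3/\kappa$ and let
$$\|u\|_E=\|\omega^{-1/2-\kappa}u\|_{L^{q_0}},\qquad\mathcal B_A=\{\|u\|_E<A\}.$$
Thus $\|\rho_su\|_\infty\lesssim s^{1/2+2\kappa}\|u\|_E$. We use the variable $p=\omega^{-1}\partial_tu$, which has law $\gamma$.

We equip $\mathcal Z_M=\mathcal F_M^2$ with the $H^1$ inner product $(\cdot,\cdot)$. The free field is then the standard Gaussian measure on $\mathcal Z_M$, and we still call it $\gamma$. The gradient $\nabla$, the Hilbert–Schmidt norm $|\cdot|$ of tensors, and the open $r$-neighborhood $S^{(r)}$ of a set refer to this structure. We write $\nabla^*$ for the adjoint in $L^2(\gamma)$, and
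$$\mathcal N=\nabla^*\nabla,\qquad\|f\|_{j,q}=\sum_{i\le j}\|\nabla^if\|_{L^q(\gamma)}.$$
Finally, $D$ is the Fréchet derivative, $\partial U$ is the $L^2$ gradient of a functional, and $\nabla_y$ is the spatial gradient.

## 2. Local theory

### 2.1. Effective Hamiltonians and Gaussian coordinates

The following lemma is proved in Section 5.

**Lemma 2.1 (Effective potentials).** *There are constants $m_N=O(N^{2\alpha+})$ and even polynomials $U_s^j$, for $2\le j\le j_*$ and $1\le s\le N$, with the following properties. The sum $U_s=\sum_{j=1}^{j_*}U^j_s$ equals (1.1) at $s=N$. Modulo constants,*

$$\partial_sU_s^j=-\tfrac12\operatorname{tr}(\dot C_s\partial^2U^j_s)+\tfrac12\sum_{0<i<j}\langle\partial U_s^i,\dot C_s\partial U_s^{j-i}\rangle.\tag{2.1}$$

*For fixed $s$, the polynomials converge on $\mathcal F_s$ as $N\to\infty$. If $\phi,h,h'\in\mathcal F_s$ and $B\ge\max(\|\phi\|_\infty,s^{1/2})$, then*

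$$\begin{aligned}|DU_s^j(\phi)h|&\lesssim s^{2+}B(B^2s^{\alpha-2})^j\|h\|_1,\\ |D^2U^j_s(\phi)(h,h')|&\lesssim s^{2+}(B^2s^{\alpha-2})^j\|h\|_2\|h'\|_2.\end{aligned}\tag{2.2}$$

*These bounds also hold for fields with values in a commutative Banach algebra.*

Define
$$H_s(u)=\tfrac12\|\omega u\|_2^2+U_s(\rho_su),\qquad w_s(u)=-\dot\rho_s\omega^{-2}(\partial U_s)(\rho_su).$$
Let $w_s^j$ be the contribution of $U^j_s$ to $w_s$. The field $w_s$ depends only on $\Pi_su$, and its frequencies lie in $[s/2,s]$. Since $\dot C_s=2\rho_s\dot\rho_s\omega^{-2}$, equation (2.1) gives

$$\partial_sH_s+DH_s\,w_s-\operatorname{div}w_s=e_s+\text{const},\qquad e_s=-\tfrac12\sum_{i+j>j_*}\langle\partial U^i_s,\dot C_s\partial U^j_s\rangle(\rho_su).\tag{2.3}$$

If $\max(\|\rho_su\|_\infty,s^{1/2})\le B\lesssim s^\nu$, then (2.2) yields

$$\|w_s\|_\infty\lesssim s^{\alpha-3+}B^3,\qquad|e_s|\lesssim s^{-100}.\tag{2.4}$$

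Let $T_{s,s'}$ be the flow of $\partial_su=w_s(u)$ from $s$ to $s'$. By (2.3), it pulls $e^{-H_{s'}}du$ back to a constant multiple of $\exp(-H_s-\int_s^{s'}e)\,du$, where $e$ is evaluated along the flow.

We now fix $A\ge1$ and let constants depend on $A$. By (2.4), $\|w_s\|_E\lesssim s^{-3/2}$ on $\mathcal B_{10A}$. This remains true for algebra-valued fields, with the Bochner version of the $E$-norm.

Choose $M_0=M_0(A)$ large, and let $N\ge M_0$. Then $T_s:=T_{M_0,s}$ and its inverse are holomorphic on $\mathcal B_{7A}$ and within $1/10$ of the identity in $C^1$. In the coordinate $x=T_s^{-1}u$, the measure $e^{-H_s}du$ is a multiple of $e^{-R_s}d\gamma$, where

$$R_s(x)=U_{M_0}(\rho_{M_0}x)+\int_{M_0}^se_{s'}(T_{s'}x)\,ds'=O(1).\tag{2.5}$$

By dominated convergence, $T_s^{\pm1}$, their derivatives, and $R_s$ converge uniformly on $\mathcal B_{6A}$ as $N\to\infty$. This holds both for fixed $s$ and for $s=N$.

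For $M_0\le M\le N$, *system $M$* is the Hamiltonian system of $H_M(u)+\frac12\|\omega p\|_2^2$, written in the variables $z=(x,p)$:

$$\partial_tz=X_M(z):=\big(K_M(x)p,\,-\omega\nabla H_M(T_Mx)\big),\qquad K_M=(DT_M)^{-1}\omega.\tag{2.6}$$

System $N$ is (1.2), and for $M>N$ we let system $M$ be system $N$. In system $M$, the frequencies above $M$ follow the free flow $\mathcal R_t$, which is orthogonal. We will use two facts repeatedly.

* System $M$ preserves $e^{-R_M}d\gamma$. Hence its flow distorts $\gamma$ by a bounded factor as long as $x$ stays in $\mathcal B_{4A}$.
* On the subset $\{\|x\|_E\le4A,\ \|p\|_E\le2M\}$ of $\mathcal Z_M$, each derivative of $X_M$ is bounded by a power of $M$. This includes algebra-valued arguments. We fix an integer $C_0$, independent of $A$, such that $X_M$ and $DX_M$ are $O(M^{C_0-10})$ in both the $E$-norm and the Euclidean norm.

### 2.2. The master estimate

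We identify vector fields with first-order differential operators. For a vector field $\mathcal L$ and an interval $I$, let
$$\mathcal L(I)f=\int_I\big(\mathcal L(f\circ\mathcal R_{-t})\big)\circ\mathcal R_t\,dt.$$

**Proposition 2.2 (Master estimate).** *There are $\epsilon>0$ and $\theta\in(1/2,1)$ such that the following holds. For $M_0\le M\le M'$, there are smooth vector fields $\mathcal L_M,\mathcal L_{M'}$ on $\mathcal Z_{M'}$ which, for $x\in\mathcal B_{4A}$, agree with $X_M,X_{M'}$ minus the free field. Their derivatives grow at most polynomially in $M'$ and $|z|$. For $|I|\le1$, $j\ge0$, and $2\le q<\infty$,*

$$\|\mathcal L_M(I)f\|_{j,q}+M^\epsilon\|(\mathcal L_{M'}-\mathcal L_M)(I)f\|_{j,q}\lesssim_{j,q}|I|^\theta\|f\|_{j+4,q}.\tag{2.7}$$

The proof is in Section 6.

### 2.3. Local well-posedness

We call a sequence of sets $\Sigma_N\subset E^2$ *stable on $I$* if, for every $\delta>0$, there is $\delta'>0$ such that
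$$\sup_{t\in I}\|\Phi_N[t]\mathbf u-\Phi_{N'}[t]\mathbf u'\|_{E^2}\le\delta$$
whenever $N,N'\ge1/\delta'$, $\mathbf u\in\Sigma_N$, $\mathbf u'\in\Sigma_{N'}$, and $\|\mathbf u-\mathbf u'\|_{E^2}\le\delta'$.

**Proposition 2.3 (Local well-posedness).** *For every $A\ge1$, there are arbitrarily small $\tau>0$ and sets $\Sigma_N$, stable on $[0,\tau]$, such that $\mu_N^\otimes((\mathcal B_A\times E)\setminus\Sigma_N)\le\tau^2$ for $N\ge M_0$.*

To formulate the induction, we use the norms
$$\|F\|_{z;r}=\sum_{j\ge0}\frac{r^j}{j!}|\nabla^jF(z)|.$$
The power series $h\mapsto F(z+h)$ with finite norm form a commutative Banach algebra $\mathfrak A_r$. Re-expansion gives

$$\|F\|_{z+h;r-|h|}\le\|F\|_{z;r},\qquad\|\partial_iF\|_{z;r'}\le(r-r')^{-1}\|F\|_{z;r}.\tag{2.8}$$

Let $0<\tau\le1$, and set
$$\zeta=\frac{\min(\epsilon,\kappa)}{20000},\qquad A_M=3A-M^{-\zeta/2},\qquad\mathcal T_M=[0,\tau]\cap M^{-C_0}\mathbb Z.$$
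Let $G_M(t)$ be the set of $z\in\mathcal Z_M$ with the following property: system $M$, with data $h\mapsto z+h$ at time $t$, has an $\mathfrak A_{M^{-\zeta}}$-valued solution on $[0,\tau]$ with $\|x\|_E\le A_M$ and $\|p\|_E\le M$. A real solution of system $M$ is *good* if $z(t)\in G_M(t)$ for all $t\in\mathcal T_M$.

**Proposition 2.4 (Induction step).** *Let $b\ge1$, let $M$ be large in terms of $A$ and $b$, and let $M'=M^{200}$. The following holds for all $z\in\mathcal Z_{M'}$ outside a set of $\gamma$-measure $M^{-b}$. If the solution $z^M$ of system $M$ with data $\Pi_Mz$ is good, then the solution $z^{M'}$ of system $M'$ with data $z$ is good, and*
$$\sup_{t\in[0,\tau]}\|z^{M'}(t)-z^M(t)\|_{E^2}\le M^{-\zeta}.$$

*Proof of Proposition 2.3.* Let $M_1$ be large, $M_{i+1}=M_i^{200}$, $\tau=M_1^{-C_0}$, and $b=3C_0$. By Picard iteration in the algebra, all data in $\mathcal Z_{M_1}$ with $\|x\|_E\le2A$ and $\|p\|_E\le M_1/2$ give good solutions. By Gaussian tail bounds, this applies to $\Pi_{M_1}z$ for all $z\in T_N^{-1}\mathcal B_A\times E$ outside a set of $\gamma$-measure $O(M_1^{-b})$.

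We apply Proposition 2.4 at every scale and remove the exceptional sets. By (2.5), their union has $\mu_N^\otimes$-measure $O(\tau^3)\le\tau^2$. Let $\Sigma_N$ be the remaining data.

For $M_i\ge N$, the solution $z^{M_i}$ is a projection of the solution of (1.2), written in the variables $(x,p)$. On $\Sigma_N$, the latter solution is therefore within $O(M_i^{-\zeta})$ of $z^{M_i}$ for every $i$.

For fixed $i$, the solutions $z^{M_i}$ stay in a bounded, convex, finite-dimensional set. On this set, the fields $X_{M_i}$ are uniformly Lipschitz and converge as $N\to\infty$. Stability now follows from Gronwall's inequality and the convergence of $T_N^{\pm1}$. ∎

### 2.4. Proof of the induction step

Set $r=M^{-\zeta}$ and $\lambda=r^{-130}$. A bound is *polynomial* if it is $O(M^C)$. An error or a set is *negligible* if, for any prescribed $b$, the auxiliary choices can be made so that its size or measure is $O(M^{-b})$. The exponent $q\in[2,\infty)$ is arbitrary. We use the facts (G1)–(G4) and Lemma 4.1 from Section 4.

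*Step 1: Trajectories and observables.* Let $\mathcal W$ be the set of $z\in(1-\Pi_M)\mathcal Z_{M'}$ with $\sup_{|t|\le1}\|\mathcal R_tz\|_{E^2}\le M^{-\kappa/2}$. Its complement is negligible. Put $G(t)=G_M(t)\times\mathcal R_t\mathcal W$.

A *trajectory* is a solution of system $M$ on $[0,\tau]$ with values in $\mathcal Z_{M'}$. For $0<\sigma\le1/2$, let $\Omega_\sigma$ be the set of trajectories with $z(t)\in G(t)^{(\sigma r)}$ for all $t\in\mathcal T_M$. Let $\Omega_\sigma(t)$ be the set of their values at time $t$.

For any $t\in[0,\tau]$ and $z\in\Omega_{1/2}(t)$, the trajectory with data $z+h$ at time $t$ exists in $\mathfrak A_{r/3}$ and satisfies

$$\|x\|_E\le A_M+Cr,\qquad\|p\|_E\le M+1.\tag{2.9}$$

Indeed, $\Pi_Mz$ is within $0.6r$ of $G_M(t')$, where $t'$ is the nearest grid time. We use (2.8), translate in time, and extend the solution by at most $M^{-C_0}$. The other modes evolve linearly.

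We define $L^q(\Omega_\sigma)$ using $\gamma$ on any time slice. Different slices give equivalent norms. An *observable* is a function $F$ of the trajectory, and $F_{[t]}$ denotes $F$ as a function of $z(t)$. We call $F$ *tame* if it is a sum of polynomially many terms
$$a\cdot(\partial^{\mathbf i}\chi)(z(t')),\qquad\chi=e^{-r^3\mathcal N}1_S,\qquad|\mathbf i|\le C.$$
Here $S$ is a Borel set, and $a$ is an observable such that $\|a_{[t]}\|_{z;cr}$ is polynomially bounded for all $t$, all $z\in\Omega_{1/2}(t)$, and each $c<1/3$. The choice $\chi=1$ is allowed.

Define an operator $\ell_t$ on observables by
$$(\ell_tF)_{[t]}=(X_{M'}-X_M)\cdot\nabla F_{[t]}.$$
On another time slice, $\ell_t$ is the pull-back of this vector field by the flow. The flow is symplectic in the variables $(T_Mx,p)$. Its inverse Jacobian can therefore be expressed through its transposed Jacobian and $(DT_M)^{\pm1}$. By (2.8) and (2.9), $\ell_t$ preserves tameness. All observables below, and their derivatives, depend on their time parameters with polynomial Lipschitz constants.

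*Step 2: Smoothing of observables.* Let $F$ be tame, let $\Lambda\in\{r^{-5},r^{-26}\}$, and let $G\subset\Omega_{1/2}(t)^{(r/10)}$. With $Q_\Lambda$ as in Lemma 4.1, we claim that

$$\nabla^j\big(F_{[t]}-Q_\Lambda(1_{G^{(1/\Lambda)}}F_{[t]})\big)\ \text{ is negligible in }L^q(G).\tag{2.10}$$

To see this, replace $\chi$ by its projection onto polynomials of degree at most $r^{-4}$. This changes each derivative of $F_{[t]}$ by $O(e^{-1/(2r)})$ in $L^2(G^{(1/\Lambda)})$. The absolute values of the coefficients of the polynomial sum to at most $M^{Cr^{-4}}$. By the algebra property, the modified observable satisfies $\|\cdot\|_{z;r/10}\le e^{r^{-5}}$ on $G^{(1/\Lambda)}$. Lemma 4.1 now gives (2.10) for $q=2$. Interpolation with the polynomial $L^\infty$-bounds gives all $q$.

Next let $\sigma<\sigma'\le1/2$. For $t'\in\mathcal T_M$, consider the tame observable

$$F^{t'}=\big(e^{-r^3\mathcal N}1_{G(t')^{((\sigma+\sigma')r/2)}}\big)(z(t')).\tag{2.11}$$

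By (G3), outside a negligible set, $F^{t'}\ge0.9$ if $z(t')\in G(t')^{(\sigma r)}$, and $F^{t'}\le0.1$ if $z(t')\notin G(t')^{(\sigma'r)}$.

Apply (2.10) with $\Lambda=r^{-5}$, together with (G2). Outside a negligible subset of $\Omega_\sigma(t)^{(r/10)}$, the function $F^{t'}_{[t]}$ is within $0.1$ of a function with Lipschitz constant $O(r^{-25})$. A union bound over $t'$ gives a set $G\subset\Omega_\sigma(t)$ such that

$$\Omega_\sigma(t)\setminus G\quad\text{and}\quad G^{(r^{26})}\setminus\Omega_{\sigma'}(t)\quad\text{are negligible.}\tag{2.12}$$

Now use (2.10) with this $G$ and $\Lambda=r^{-26}$. For every tame $F$, we obtain a function $f$ on all of $\mathcal Z_{M'}$ such that, up to negligible errors,

$$\|f\|_{j,q}\lesssim\lambda^j\|F\|_{L^q(\Omega_{\sigma'})},\qquad\nabla^jf=\nabla^jF_{[t]}\ \text{ in }L^q(\Omega_\sigma(t)).\tag{2.13}$$

*Step 3: Time regularity.* In Steps 3 and 4, we replace $z(t)$ by $\mathcal R_{-t}z(t)$. This preserves $\gamma$ and the norms $\|\cdot\|_{j,q}$. Suppose that $\|f\|_{j,q}\lesssim_jB\lambda^j$. We claim that

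$$\|f(z(t_2))-f(z(t_1))\|_{L^q(\Omega_{1/2})}\lesssim B\lambda^5|I|^\theta,\qquad I=[t_1,t_2].\tag{2.14}$$

For an interval $J$, let $t_J$ be its left endpoint, $t_J'$ its midpoint, and $J^+$ its right half. Successive bisection of Riemann sums gives
$$f(z(t_2))-f(z(t_1))=\mathcal L_M(I)f(z(t_1))+\sum_J\big[\mathcal L_M(J^+)f(z(t'_J))-\mathcal L_M(J^+)f(z(t_J))\big],$$
where $J$ runs over the dyadic subintervals of $I$.

Put $\delta=\lambda^4|I|^\theta$. If $\delta>\lambda^{-1}$, then (2.14) is trivial. Otherwise, we show that its left side is $O_k(B\delta+BM^C\delta^k)$, with $C$ independent of $k$. The case $k=1$ follows from the polynomial bound on the vector field. For the step from $k$ to $k+1$, apply the hypothesis to $\mathcal L_M(J^+)f$ in the identity above. By (2.7), this replaces $B$ by $B\lambda^4|J|^\theta$. The sum over $J$ converges because $2\theta>1$. Taking $k$ large proves (2.14).

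*Step 4: One Duhamel iteration.* Let $W(t)$ be a tame family. Suppose that $\|W(t)\|\le B$ and $\|W(t)-W(t')\|\le B|t-t'|^\theta$ in $L^q(\Omega_{\sigma'})$, where $B$ is a power of $M$. We claim that, for $\sigma<\sigma'$,

$$\Big\|\int_I\ell_tW(t)\,dt\Big\|_{L^q(\Omega_\sigma)}\lesssim M^{-\epsilon}\lambda^{25}B|I|^\theta.\tag{2.15}$$

Choose $\sigma<\sigma''<\sigma'$. Let $f_t$ be given by (2.13) for $W(t)$, the time $t$, and the pair $(\sigma'',\sigma')$. Put $\mathcal L=\mathcal L_{M'}-\mathcal L_M$.

We approximate the integral by $\sum_J\mathcal L(J)f_{t_J}(z(t_J))$ over a dyadic partition of polynomially small mesh. The error is $|I|$ times a negligible quantity. We choose the mesh first and then the accuracy in (2.13).

The sum for the trivial partition is $O(M^{-\epsilon}\lambda^4B|I|^\theta)$. Bisecting $J$ changes the sum by
$$\big[\mathcal L(J^+)f_{t_J}(z(t_J'))-\mathcal L(J^+)f_{t_J}(z(t_J))\big]+\mathcal L(J^+)(f_{t'_J}-f_{t_J})(z(t'_J)).$$
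By (2.7) and (2.14), the bracket is $O(M^{-\epsilon}\lambda^9B|J|^{2\theta})$. For the last term, we have on $\Omega_{\sigma''}$, up to a negligible error,
$$(f_{t_J'}-f_{t_J})(z(t_J'))=W(t_J')-W(t_J)+f_{t_J}(z(t_J))-f_{t_J}(z(t'_J)).$$
This is $O(\lambda^5B|J|^\theta)$ in $L^q$.

By (G2), the function $f_{t_J'}-f_{t_J}$ satisfies the hypothesis of Lemma 4.1 with $\Lambda=\lambda$. Using (2.12), we can therefore replace it on $\Omega_\sigma(t_J')$ by a function with $\|\cdot\|_{4,q}\lesssim\lambda^{25}B|J|^\theta$. This changes its gradient negligibly. Since $\mathcal L(J^+)$ has first order and polynomially bounded coefficients on this set, (2.7) bounds the last term by $M^{-\epsilon}\lambda^{25}B|J|^{2\theta}$. Summing over $J$ proves (2.15).

*Step 5: The Dyson expansion.* Define
$$\mathcal D_0=1,\qquad\mathcal D_k(t_1,t_2)F=\int_{t_1}^{t_2}\ell_t\mathcal D_{k-1}(t,t_2)F\,dt.$$
Let $z^\varepsilon$ solve $\partial_tz=X_M+\varepsilon(X_{M'}-X_M)$. Differentiating $\sum_{k\le k_0}\varepsilon^k(\mathcal D_k(t,t_2)F)_{[t]}(z^\varepsilon(t))$ in $t$ gives

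$$\begin{aligned}F_{[t_2]}(z^\varepsilon(t_2))={}&\sum_{k\le k_0}\varepsilon^k(\mathcal D_k(t_1,t_2)F)_{[t_1]}(z^\varepsilon(t_1))\\&+\varepsilon^{k_0+1}\int_{t_1}^{t_2}(\ell_t\mathcal D_{k_0}(t,t_2)F)_{[t]}(z^\varepsilon(t))\,dt,\end{aligned}\tag{2.16}$$

as long as the terms are defined.

We take for $F$ the observables (2.11) with $(\sigma,\sigma')=(1/10,1/5)$, and the components of $(\omega^{-1/2-\kappa}z(t'))(y)$ for all $t'$ and $y$. They are all $O(1)$ in $L^q(\Omega_{1/2})$.

Note that $\lambda^{25}\le M^{\epsilon/6}$. We iterate (2.15), decreasing $\sigma$ slightly each time, and then apply (2.13). We use Markov's inequality with large $q$ on a polynomial net of parameters. For any fixed $k_0$ and $j_0$, this shows that, outside a negligible subset of $\Omega_{2/5}$,

$$|\nabla^j(\mathcal D_k(t_1,t_2)F)_{[t]}(z(t))|\le\lambda^jM^{-\epsilon k/2}\qquad(1\le k\le k_0,\ j\le j_0)\tag{2.17}$$

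for all these $F$ and all $t_1,t_2,t$. We call such trajectories *regular*.

*Step 6: Recovery of analyticity.* We claim that every regular trajectory satisfies $z(t_0)\in G_{M'}(t_0)$ for all $t_0$. Let $r'=r^{200}$ and
$$z_k(t)=(\mathcal D_k(t_0,t)z(t))_{[t_0]},$$
viewed as a power series at $z(t_0)$.

We bound its Taylor coefficients of order at most $j_0$ by (2.17), noting that $r'\lambda\ll1$. By tameness, the remaining coefficients contribute at most $(8r'/r)^{j_0}M^{C(k)}$ to the norm at radius $2r'$. If $j_0$ is large in terms of $k_0$, it follows that
$$\|z_k(t)\|_{E^2}\lesssim M^{-\epsilon k/2}\quad\text{with values in }\mathfrak A_{2r'},\qquad1\le k\le k_0.$$

Let $\hat z^\varepsilon=\sum_{k\le k_0}\varepsilon^kz_k$. By (2.16), $\partial_t\hat z^\varepsilon$ is the Taylor polynomial in $\varepsilon$ of $(X_M+\varepsilon(X_{M'}-X_M))(\hat z^\varepsilon)$. By (2.9), the latter is holomorphic and $O(M^C)$ for $|\varepsilon|\le M^{\epsilon/4}$. In this step, $C$ is independent of $k_0$. Cauchy's estimate and (2.8) show that $\hat z=\hat z^1$ satisfies
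$$\mathsf e:=\partial_t\hat z-X_{M'}(\hat z),\qquad\|\mathsf e\|_{\mathfrak A_{r'}}+\|\nabla\mathsf e\|_{\mathfrak A_{r'}}\le M^{C-\epsilon k_0/4}.$$

Up to an error of this size, the matrix $Y=\operatorname{diag}(DT_{M'}(\hat x),1)\nabla\hat z$ solves a linear Hamiltonian equation. If $\mathbb J$ is the constant symplectic matrix, then $Y^{\mathsf T}\mathbb JY$ is constant up to such an error. Since $\nabla\hat z(t_0)=1$, we conclude for large $k_0$ that $\|(\nabla\hat z)^{\pm1}\|_{\mathfrak A_{r'}}\le M^C$.

We seek the exact solution of system $M'$ in the form $\hat z+(\nabla\hat z)\xi$. This leads to
$$\partial_t\xi=(\nabla\hat z)^{-1}\big(-\mathsf e-(\nabla\mathsf e)\xi+O(M^C\|\xi\|^2)\big),\qquad\xi(t_0)=0.$$
For large $k_0$, a continuity argument in $\mathfrak A_{r'}$ gives a solution on $[0,\tau]$ with $\|\xi\|\le M^{C-\epsilon k_0/4}$. The exact solution is thus within $O(M^{-\epsilon/2})$ of $z_0$. Since $A_M+Cr\le A_{M'}$, the claim follows from (2.9).

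*Step 7: Persistence.* Let $z$ be as in Proposition 2.4. After removing a negligible set, its trajectory lies in $\Omega_{1/10}$, is regular, and satisfies $F^{t'}\ge0.9$ for all $t'\in\mathcal T_M$. Step 6 with $t_0=0$ gives the existence of $z^{M'}$ and the bound on $z^{M'}-z^M$. It remains to show that $z^{M'}$ is good.

Let $\Psi_t$ be the trajectory of system $M$ which passes through $z^{M'}(t)$ at time $t$. Let $t_*$ be the first time at which $\Psi_t$ leaves $\Omega_{1/3}$, or $\tau$ if there is none. We apply (2.16) with $\varepsilon=1$, $t_1=0$, $t_2\le t_*$, and $F=F^{t'}$.

The integrand in the remainder is always polynomially bounded. By (2.17), it is at most $M^{-1}$ when $\Psi_t$ is regular. The map $z\mapsto z^{M'}(t)$ distorts $\gamma$ by a bounded factor. Fubini's theorem and Markov's inequality therefore bound the remainder by $2M^{-1}$ outside a negligible set. Hence $F^{t'}(\Psi_t)\ge1/2$ for all $t\le t_*$ and $t'\in\mathcal T_M$.

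Now take a sufficiently fine polynomial grid which contains $\mathcal T_{M'}$. After removing another negligible set, $\Psi_t$ is regular and lies in $\Omega_{1/5}$ at every grid time $t\le t_*$. Since $\Psi_t$ moves with polynomial speed, it cannot leave $\Omega_{1/3}$. Step 6 then gives $z^{M'}(t)\in G_{M'}(t)$ for all $t\in\mathcal T_{M'}$. ∎

## 3. Global theory

The following estimate is proved in Section 7.

**Proposition 3.1 (Uniform tails).** *For every $\kappa>0$, there are $c,C>0$ such that $\mu_N(\|u\|_{\mathcal C^{-1/2-\kappa}}>A)\le Ce^{-A^c}$ for all $N$ and $A\ge1$.*

In particular, the measures $\mu_N^\otimes$ are tight on $E^2$.

### 3.1. Global well-posedness

**Proposition 3.2.** *For all $T,\delta>0$, there are sets $\Sigma_N$, stable on $[-T,T]$, such that $\mu_N^\otimes(\Sigma_N)\ge1-\delta$ for large $N$.*

*Proof.* Let $P_K$ be a Littlewood–Paley piece. We combine the fundamental theorem of calculus, the identity $\partial_tu=\omega p$, the invariance of $\mu^\otimes_N$, and Proposition 3.1. This gives
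$$\mathbb E\sup_{|t|\le T}\|P_Ku(t)\|_{q_0}^k\lesssim_{k,T}K^{1+k(1+\kappa)/2}.$$
Taking $k>2/\kappa$ and summing over $K$, we bound $\mathbb E\sup_{|t|\le T}\|u(t)\|_E$ uniformly in $N$. We can thus choose $A$ such that $u(t)$ stays in $\mathcal B_A$ with probability at least $1-\delta/4$.

Let $\tau$ and $\Sigma'_N$ be as in Proposition 2.3. Consider the sets
$$\{\mathbf u:\Phi_N[j\tau]\mathbf u\in\Sigma_N'\text{ for all }0\le j\le T/\tau\}.$$
They are stable on $[0,T]$, by induction on $j$. By invariance, their complements have measure at most $\delta/4+(T/\tau+1)\tau^2$. We choose $\tau$ small and treat negative times by time reversal. ∎

*Proof of Theorem 1.2 (1).* Let $\Sigma_N$ be as in Proposition 3.2, and let
$$\Sigma=\bigcap_{N_0}\overline{\bigcup_{N\ge N_0}\Sigma_N}.$$
By tightness, the convergence in Theorem 1.1 also holds on $E^2$. Hence $\mu^\otimes(\Sigma)\ge1-\delta$.

For $\mathbf u\in\Sigma$, choose $\mathbf u_k\in\Sigma_{N_k}$ with $N_k\to\infty$ and $\mathbf u_k\to\mathbf u$. By stability, $\Phi_{N_k}[\cdot]\mathbf u_k$ converges uniformly on $[-T,T]$. The limit $\Phi^{T,\delta}\mathbf u$ is independent of the choices and continuous on $\Sigma$. We extend it by zero.

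Let $\mathbf u_N\to\mathbf u$ be as in the theorem. By tightness, the convergence in probability holds in $E^2$. Stability then gives, for every $\delta'>0$,
$$\limsup_{N\to\infty}\mathbb P\Big(\sup_{|t|\le T}\|\Phi_N[t]\mathbf u_N-\Phi^{T,\delta}[t]\mathbf u\|_{E^2}>\delta'\Big)\le2\delta.$$
At least one such coupling exists. The maps $\Phi^{T,\delta}$ are therefore Cauchy in $\mu^\otimes$-measure as $\delta\to0$ and $T\to\infty$. Their limit $\Phi$ satisfies (1) for every coupling. ∎

### 3.2. Invariance

*Proof of Theorem 1.2 (2) and (3).* The random variables $\Phi_N[t']\mathbf u_N$ have laws $\mu_N^\otimes$ and converge in probability to $\Phi[t']\mathbf u$. This proves (2). It also allows us to apply (1) to these data. Property (3) then follows from the group property of $\Phi_N$. ∎

## 4. Ingredients and tools

### 4.1. Gaussian analysis

The following standard facts hold with constants independent of the dimension.

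**(G1)** For $1<q<\infty$ and tensor-valued $F$, one has $\|\nabla^*F\|_{j,q}\lesssim\|F\|_{j+1,q}$. This follows from Meyer's inequalities [N, Section 1.5].

**(G2)** For $2\le q\le\infty$, one has $\|\nabla^je^{-s\mathcal N}f\|_{L^q}\le\sqrt{j!}\,s^{-j/2}\|f\|_{L^q}$. This follows from Mehler's formula and Bessel's inequality.

**(G3)** The operator $\cos(t\sqrt{\mathcal N})$ has propagation speed one [Si]. Thus, if $\pi$ is even and $\widehat\pi$ is supported in $[-d,d]$, then $\pi(\sqrt{\mathcal N})f$ on a set $S$ depends only on $f$ on $S^{(d)}$. If $f=0$ on $S^{(d)}$, cutting off the Fourier transform of a Gaussian gives
$$\|\nabla^je^{-s\mathcal N}f\|_{L^2(S)}\lesssim_js^{-j/2}e^{-cd^2/s}\|f\|_{L^2}.$$

**(G4)** For Hilbert-valued $F$, one has $|\nabla^jF|^2=\mathbb E|D^jF(\xi_1,\dots,\xi_j)|^2$, where the $\xi_i$ are independent with law $\gamma$. Since $\mathbb E\|\xi_i\|_E^2\lesssim1$, bounds on Fréchet derivatives in $E$ imply Hilbert–Schmidt bounds.

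### 4.2. Local smoothing

**Lemma 4.1.** *Let $j,n\ge0$, let $\Lambda$ be large in terms of $j$ and $n$, and let $G'=G^{(1/\Lambda)}$. Assume that $|\nabla^kF|\le e^\Lambda k!\Lambda^k$ on $G'$ for all $k$. Then $Q_\Lambda=1-(1-e^{-\Lambda^{-10}\mathcal N})^n$ satisfies*
$$\|\nabla^j(F-Q_\Lambda(1_{G'}F))\|_{L^2(G)}\lesssim_{j,n}\Lambda^{5j-n}(1+\|F\|_{L^2(G')}).$$

By (G2), we also have $\|Q_\Lambda f\|_{j,q}\lesssim_{j,n}\Lambda^{5j}\|f\|_{L^q}$.

*Proof.* Let $m=\lceil\Lambda\rceil$ and $\pi(\xi)=1-(1-(\sin\xi/\xi)^{2m})^m$. Then $\widehat\pi$ is supported in $[-2m^2,2m^2]$, and
$$0\le\pi\le\min(1,m\xi^{-2m}),\qquad1-\pi\le(m\xi^2)^m.$$
Write $\pi_L=\pi(\sqrt{\mathcal N}/L)$, and set $\chi=\pi_{16m^3}1_{G^{(3/(4\Lambda))}}$.

By (G3), $\chi$ equals one on $G^{(5/(8\Lambda))}$ and is supported in the closure of $G^{(7/(8\Lambda))}$. Moreover, $\|\nabla^k\chi\|_{L^2}\le m(16m^3)^k$ for $k\le2m$. The chaos expansion gives
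$$\|\mathcal N^mf\|_{L^2}\le2^m\|\nabla^{2m}f\|_{L^2}+(4m)^m\|f\|_{L^2}.$$
With the Leibniz rule, we obtain $\|\mathcal N^m(\chi F)\|_{L^2}\le(Cm^3)^{2m}$.

Let $F_1=\pi_{m^4}(1_{G'}F)$ and $F_2=1_{G'}F-F_1$. On $G_1=G^{(1/(2\Lambda))}$, (G3) gives $F_2=(1-\pi_{m^4})(\chi F)$. Hence, for $k\le j$,
$$\|\nabla^kF_2\|_{L^2(G_1)}\le m^{4k}m^{-7m}(Cm^3)^{2m}\le e^{-\Lambda}.$$
We apply (G2) to $1_{G_1}F_2$ and (G3) to the rest of $F_2$. This shows that $\nabla^j(1-Q_\Lambda)F_2$ is $O(\Lambda^{5j}e^{-\Lambda}(1+\|F\|_{L^2(G')}))$ in $L^2(G)$.

Finally, the spectral theorem gives
$$\|\nabla^j(1-Q_\Lambda)F_1\|_{L^2}\le\sup_{\xi\ge0}\xi^j(\Lambda^{-10}\xi^2)^n\pi(\xi/m^4)\,\|F\|_{L^2(G')}\lesssim\Lambda^{4j-2n}\|F\|_{L^2(G')}.\qquad∎$$

### 4.3. Counting

The basic counting lemma [B2, Lemma 4.15] states that, uniformly in $k\in\mathbb Z^3$ and $m\in\mathbb R$,

$$\#\{n\in\mathbb Z^3:\langle n\rangle\sim L,\ |\langle n+k\rangle\pm\langle n\rangle-m|\le1\}\lesssim\frac{L^3}{\min(\langle k\rangle,L)}.\tag{4.1}$$

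## 5. Effective potentials

*Proof of Lemma 2.1.* We represent a homogeneous polynomial of degree $2m$ on $\mathcal F_s$ as
$$\int\prod_{i=1}^m\phi(y_i)\phi(y_i')\,d\mathsf k,$$
where $\mathsf k$ is a translation-invariant measure. We use the norm
$$\|\mathsf k\|_s=\int\prod_i(1+s|y_i-y_i'|)\,d|\mathsf k|.$$
Let $U_s^{j,m}$, where $1\le m\le j+1$, be the part of $U^j_s$ of degree $2m$. We construct kernels with

$$\|U_s^{j,m}\|_s\lesssim s^{d(j,m)+},\qquad d(j,m)=3-m-j(1-\alpha).\tag{5.1}$$

Hölder's inequality then gives (2.2), including its algebra-valued version.

On $\mathcal F_s$, we may replace $V$ by $V_s=\rho_{4s}V$. The convolution kernels satisfy

$$|V_s(y)|\lesssim s^{3+\alpha}\langle sy\rangle^{-3-\alpha},\qquad|C_s(y)|\lesssim s\langle sy\rangle^{-1},\qquad|\dot C_s(y)|\lesssim\langle sy\rangle^{-10}.\tag{5.2}$$

In the quartic term we have $y_i=y_i'$, and $\mathcal M_s$ has the kernel $V_s(y)C_s(y)$. This proves (5.1) for $j=1$. Equation (2.1) for $j=1$ is the definition of Wick ordering.

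For $j\ge2$, we argue by increasing $j$ and decreasing $m$. Let $F_s^{j,m}$ be the part of degree $2m$ of the right side of (2.1). A contraction with $\dot C_s$ either removes one pair $(y_i,y_i')$ or merges two pairs into one. In the second case, the new weight is at most the product of the two old weights and the weight of the contracted line.

By (5.2), the weighted $L^\infty$-norm of $\dot C_s$ is $O(1)$ and its weighted $L^1$-norm is $O(s^{-3})$. These control the linear and the quadratic term in (2.1), respectively. Hence
$$\|F_s^{j,m}\|_s\lesssim s^{d(j,m)-1+}.$$
If $d(j,m)<0$, we set $U_s^{j,m}=-\int_s^NF_{s'}^{j,m}ds'$, and (5.1) follows.

Otherwise, $m=1$ and $0\le d(j,1)\le2\alpha<1$. In this case, we set
$$c^j_s=\int_1^sF_{s'}^{j,1}(1)\,ds',\qquad U_s^{j,1}(\phi)=c_s^j\|\phi\|_2^2-\int_s^N\big(F^{j,1}_{s'}(\phi)-F_{s'}^{j,1}(1)\|\phi\|_2^2\big)ds'.$$
The last integrand is the integral of $\phi(y)(\phi(y')-\phi(y))$ against the kernel of $F^{j,1}_{s'}$. Since $\phi=\rho_{2s}\phi$ on $\mathcal F_s$, it has a kernel with
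$$\|\cdot\|_s\lesssim(s/s')\|F_{s'}^{j,1}\|_{s'}.$$
This is integrable in $s'$ and gives (5.1).

We define $c_s=\sum_jc_s^j$ and $m_N=2c_N$. The convergence as $N\to\infty$ follows from the same induction and dominated convergence. ∎

**Remark 5.1 (Trees).** For $j\ge2$, the polynomial $U_s^{j,j+1}$ comes only from the quadratic term in (2.1). Its kernel is an integral of tree graphs whose edges are $V_{s'}$ or $\dot C_{s'}$ with $s'\ge s$. This has two consequences.

(i) The bound $s^{d(j,j+1)+}$ for the total mass persists if every edge is replaced by its radial majorant from (5.2).

(ii) The associated multilinear form vanishes if all arguments but one have frequencies at most $cs$, where $c=1/(8j_*)$. Indeed, cut any edge $\dot C_{s'}$. On one of its two sides, the total frequency is less than $s/2$.

## 6. Proof of the master estimate

For a matrix-valued function $K(x)$, define the vector field
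$$\mathcal A[K]f=\nabla_p^*(K^{\mathsf T}\nabla_xf)-\nabla_x^*(K\nabla_pf).$$

For fixed $h$, the quantity $-(\nabla H_s,\omega h)$ is the divergence of the constant field $\omega h$ with respect to $e^{-H_s}du$. It therefore equals the divergence of $K_sh$ with respect to $e^{-R_s}d\gamma$. By (2.6), this gives

$$X_sf=\mathcal A[K_s]f-(K_s^{\mathsf T}\nabla R_s,\nabla_pf).\tag{6.1}$$

The free field is $\mathcal A[\omega]$.

### 6.1. The first-order term

**Lemma 6.1.** *Let $\mathcal X_s=\mathcal A[-Dw_s^1(x)\omega]$ and $|I|\le1$. Then*
$$\|\mathcal X_s(I)f\|_{j,q}\lesssim\min\big(s^{\alpha-3/2+}|I|^{1/2},\,s^C|I|\big)\|f\|_{j+4,q}.$$

*Proof.* We work in an orthonormal eigenbasis of $\omega$. Let $\mathsf a^-=\partial_x$ and $\mathsf b^-=\partial_p$, and let $\mathsf a^+,\mathsf b^+$ be their adjoints. Up to a constant, $U^1_s(\rho_sx)$ is a Wick polynomial of degree four. Therefore
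$$\mathcal X_s=3\sum\mathsf v_{1234}\,\dot\rho_1\rho_2\rho_3\rho_4\,\omega_2:\!(\mathsf b_2^+\mathsf a_1^--\mathsf a_1^+\mathsf b_2^-)(\mathsf a_3^++\mathsf a_3^-)(\mathsf a_4^++\mathsf a_4^-)\!:,$$
where the subscripts label the four summation indices and the colons denote normal ordering. In Fourier variables, the symmetric tensor $\mathsf v$ is supported on $n_1+\dots+n_4=0$, and
$$\mathsf v=\frac{g\widehat V_S}{\omega_1\omega_2\omega_3\omega_4},\qquad\widehat V_S=\frac13\sum_{1\le i<j\le3}\widehat V(n_i+n_j)\lesssim s^\alpha,\qquad\omega_i=\langle n_i\rangle.$$

We expand in the operators $\mathsf a^\pm+i\varepsilon\mathsf b^\pm$, $\varepsilon=\pm1$, which diagonalize the free flow. Then we symmetrize in the four indices. Put $\varrho_i=\dot\rho_i\prod_{k\ne i}\rho_k$. Let $\varrho_+$ and $\varphi_+$ be the sums of $\varrho_i$ and $\varepsilon_i\omega_i$ over the creation indices, and define $\varrho_-$ and $\varphi_-$ from the annihilation indices. With $\varphi=\varphi_++\varphi_-$, the coefficients of $\mathcal X_s(I)$ are constant multiples of

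$$\mathsf h=\mathsf v\,(\varrho_-\varphi_+-\varrho_+\varphi_-)\int_Ie^{\pm it\varphi}dt.\tag{6.2}$$

In particular, they vanish if all four operators have the same type.

A term with $k$ creation operators has the form $(\nabla^*)^k(\mathsf h\nabla^{4-k}f)$. By (G1), it suffices to bound $\mathsf h$ as an operator from the annihilation indices to the creation indices. The bound $s^C|I|$ is immediate.

For the other bound, we use
$$\Big|\int_Ie^{it\varphi}dt\Big|^2\lesssim\frac{|I|}{\langle\varphi\rangle},\qquad|\varrho_i|\lesssim s^{-1}1_{|n_i|\ge s/2},\qquad|n_i|\le s.$$
The operator is block diagonal, and we estimate each block in the Hilbert–Schmidt norm. At the cost of a factor $\log s$, we may restrict $\varphi$ to a unit interval. After removing the factor $s^{2\alpha}|I|$, we must bound the sum of squares by $s^{-3+}$.

*Case 1: $n_1$ against $(n_2,n_3,n_4)$.* The blocks are indexed by $n_1$, and the bracket in (6.2) is $O(\omega_1/s)$. We may assume that $\omega_2\sim s$. Summing first over $n_3$ with (4.1), we obtain
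$$s^{-4}\sum_{n_3,n_4}\omega_3^{-2}\omega_4^{-2}1_{|\varphi-m|\le1}\lesssim s^{-3+}\sum_{|n_4|\le s}\omega_4^{-2}\langle n_1+n_4\rangle^{-1}\lesssim s^{-3+}.$$

*Case 2: $(n_1,n_2)$ against $(n_3,n_4)$.* The blocks are indexed by $k=n_1+n_2$. By symmetry, it suffices to treat $(\varrho_3+\varrho_4)\varphi_{12}$, where $\varphi_{12}=\varepsilon_1\omega_1+\varepsilon_2\omega_2$. We claim that

$$\sum_{n_1+n_2=k}\frac{\varphi_{12}^2}{\omega_1^2\omega_2^2}1_{|\varphi_{12}-m|\le1}\lesssim\log s.\tag{6.3}$$

Let $\min(\omega_1,\omega_2)\sim L$. The summand is $O(L^{-2})$, and there are three possibilities.

* If $\langle k\rangle\gtrsim L$, there are $O(L^2)$ terms by (4.1).
* If $\langle k\rangle\ll L$ and $\varepsilon_1=\varepsilon_2$, there are $O(L^2)$ terms because the radial derivative of $\varphi_{12}$ has size one.
* If $\langle k\rangle\ll L$ and $\varepsilon_1=-\varepsilon_2$, the summand is $O(|k|^2L^{-4})$ and there are $O(L^3/\langle k\rangle)$ terms. This gain plays the role of the sine cancellation in [GKO, B2].

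Each dyadic $L$ thus contributes $O(1)$, which proves (6.3). The remaining sum over $n_3+n_4=-k$ of $(\varrho_3+\varrho_4)^2\omega_3^{-2}\omega_4^{-2}$ is $O(s^{-3})$. ∎

### 6.2. The higher-order terms

*Proof of Proposition 2.2.* Operator norms below are taken on $H^1$, and $x$ lies in the complex ball $\mathcal B_{6A}$. Put $\iota=\alpha-1+5\kappa<-1/2$. By (2.2),

$$\|Dw_s^j\,\omega\|\lesssim s^{j\iota}\quad\text{on }\mathcal B_{7A}.\tag{6.4}$$

The matrix $S_s=(DT_s)^{-1}$ satisfies $\partial_sS_s=-S_sDw_s(T_sx)$. Let $n(s)$ be the norm of $S_s-1$ on frequencies at least $s/2$. On these frequencies, $Dw_{s'}$ vanishes for $s'<s/2$. For $s/2\le s'\le s$, it has norm $O(s^{\iota-1})$, and its range has frequencies at least $s'/2$. Thus
$$n(s)\lesssim s^\iota\big(1+\sup_{s'\le s}n(s')\big).$$
Since $M_0$ is large, we obtain $n(s)\lesssim s^\iota$.

Next, (2.4) and $\alpha<1/2$ give $\|T_sx-x\|_\infty\lesssim1$. By (5.1) for the quartic kernel,
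$$\|(Dw_s^1(T_sx)-Dw_s^1(x))\omega\|\lesssim s^{\alpha-3/2+3\kappa}.$$
Combining these estimates, we find $\epsilon>0$ such that

$$\partial_sK_s=-Dw^1_s(x)\omega+K_s',\qquad\|K_s'\|\lesssim s^{-1-\epsilon}.\tag{6.5}$$

We turn to the last term in (6.1). The function $e_s\circ T_s$ depends only on $\Pi_sx$, and its gradient is $O(s^{-100})$ by Cauchy's estimate. By (2.5), $|\nabla R_s|\lesssim1$, and the part of $\nabla R_s$ at frequencies at least $s/2$ is $O(s^{-99})$. We also have $\|K_s\Pi_s\|\lesssim s$. Together with (6.4) and (6.5), this shows that
$$v_s:=\partial_s(K_s^{\mathsf T}\nabla R_s)=O(s^{-1-\epsilon}).$$

Let $\chi$ be a smooth function of $\|x\|_E^{q_0}$ which equals one on $\mathcal B_{4A}$ and vanishes outside $\mathcal B_{5A}$. Define
$$\mathcal L_M=-(\chi\,\omega\nabla R_{M_0},\nabla_p)+\int_{M_0}^{\min(M,N)}\Big(\mathcal X_s+\mathcal A[\chi K_s']-(\chi v_s,\nabla_p)\Big)ds.$$
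By (6.1), this agrees with $X_M-\mathcal A[\omega]$ for $x\in\mathcal B_{4A}$.

By Cauchy's estimate and (G4),
$$|\nabla^j(\chi K_s'h)|\lesssim_js^{-1-\epsilon}|h|,\qquad|\nabla^j(\chi v_s)|\lesssim_js^{-1-\epsilon},$$
and the same holds for the transpose of $K_s'$. By (G1), the last two terms in the integral map $\|\cdot\|_{j+2,q}$ to $\|\cdot\|_{j,q}$ with norm $O(s^{-1-\epsilon})$. The term outside the integral is $O(1)$ in the same sense.

Finally, we interpolate between the two bounds in Lemma 6.1. After decreasing $\epsilon$, this gives the bound $s^{-1-\epsilon}|I|^\theta$ for some $\theta>1/2$. Integration in $s$ proves (2.7). ∎

## 7. Large fields

The polynomial $U_s$ need not be bounded below, so we truncate it. Let $\vartheta$ be a smooth function which equals the identity on $[-s^\nu,s^\nu]$ and is constant on each side outside $[-2s^\nu,2s^\nu]$. We require $|\vartheta'|+s^\nu|\vartheta''|\lesssim1$.

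Let $U_s'=U_s-U_s^1-c_s\|\cdot\|_2^2$, extended to bounded functions through the kernels from Section 5. Set
$$\widetilde U_s(\phi)=U_s^1(\phi)+c_s\|\phi\|_2^2+U_s'(\vartheta(\phi)),\qquad d\widetilde\mu_s\propto e^{-\widetilde U_s(\rho_su)}d\gamma.$$
Then $\widetilde\mu_N=\mu_N$, and $\widetilde U_s=U_s$ where $\|\phi\|_\infty\le s^\nu$. Since $\widetilde U_s\ge-s^C$ for large $s$, Jensen's inequality gives

$$d\widetilde\mu_s/d\gamma\lesssim e^{s^C}.\tag{7.1}$$

**Lemma 7.1 (Single-scale estimate).** *For $1\le s\le N$, it holds that $\widetilde\mu_s(\|\rho_{4s}u\|_\infty>Cs^{\nu_0})\le Ce^{-s^c}$.*

*Proof.* We may assume that $s$ is large. Write $\phi=\rho_su$ and $v=\rho_{4s}u$.

*Step 1: Weights.* Let $1\le L\le L_*:=s^{3/(4-2\alpha)}$. Note that $L_*\le s^{1-c}$. Choose $\psi_0\in\mathcal F_L$ with
$$\psi_0\sim L^3\langle Ly\rangle^{-4},\qquad|\nabla_y\psi_0|\lesssim L^4\langle Ly\rangle^{-5}.$$
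For instance, convolve $\langle y\rangle^{-4}$ with a nonnegative band-limited Schwartz function, rescale, and periodize. For $L=1$, take $\psi_0=1$.

The weight $\psi=\omega^{-\alpha}\psi_0$ satisfies
$$\psi\sim(|y|+L^{-1})^{\alpha-3},\qquad|\nabla_y\psi|^2/\psi\lesssim\min(L^{2-\alpha}\psi_0,\,L^2\psi).$$
Its maximal function is $O(\psi)$. Hence, if a kernel has a radially nonincreasing majorant of integral one, convolution with it maps $\psi$ to $O(\psi)$ and is bounded on $L^2(\psi^{\pm1})$. We write $\|\cdot\|_\psi$ for the norm of $L^2(\psi)$, and define
$$\mathcal K=\|\nabla_yv\|_\psi^2,\quad\mathcal E=\int\psi\phi^2\omega^\alpha(\phi^2),\quad\mathcal Y=\int\psi_0\phi^4,\quad\mathcal Q=\int\frac{|\nabla_y\psi|^2}{\psi}(\phi^2+v^2).$$

By subordination, $\omega^\alpha f(y)=f(y)+\int(f(y)-f(y'))\mathsf j(y-y')dy'$ with $\mathsf j\sim|y|^{-3-\alpha}$. It follows that
$$2\mathcal E=\mathcal Y+\int\psi\phi^4+\iint\psi(y)(\phi^2(y)-\phi^2(y'))^2\,\mathsf j(y-y')\,dy\,dy'.$$
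We have $\int V_s=1$, $|V_s|\lesssim\mathsf j$, and $\|V_s\|_1\lesssim s^\alpha$. The Cauchy–Schwarz inequality therefore gives

$$\|\omega^\alpha(\phi^2)\|_\psi^2\lesssim s^\alpha\mathcal E.\tag{7.2}$$

Moreover, $\|v-\phi\|_\psi\lesssim s^{-1}\mathcal K^{1/2}$ and $L^{2-\alpha}\le s^{3/2}$. Thus $\mathcal Q\lesssim s^{3/2}\mathcal E^{1/2}+(L/s)^2\mathcal K$.

Finally, write $\rho_s(\psi v)=\psi\phi+\Gamma$. The commutator $\Gamma=[\rho_s,\psi]v$ involves only $(1-\rho_{s/4})v$. Since $|\psi(y-y')-\psi(y)|\lesssim L|y'|\langle Ly'\rangle^3\psi(y)$, we obtain

$$\|\Gamma/\psi\|_\psi\lesssim Ls^{-2}\mathcal K^{1/2}.\tag{7.3}$$

*Step 2: Coercivity.* Put $\delta=(1-2\alpha)/10$. Consider the event

$$\|\phi\|_\infty\le s^{2-\alpha/2-\delta}/L.\tag{7.4}$$

If $L=1$, then $\Gamma=0$ and we impose no condition. Let $\xi=\rho_{4s}(\psi v)$ and $\widetilde H=\frac12\|\omega u\|_2^2+\widetilde U_s(\phi)$. We claim that, on this event,

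$$D\widetilde H\,\xi\ge c(\mathcal E+\mathcal K)-Cs^3.\tag{7.5}$$

The Gaussian part of $\widetilde H$ contributes at least $(\mathcal K-\mathcal Q)/2$. By (7.2)–(7.4), the quartic part of $U^1_s$ contributes $g\mathcal E+O(s^{-\delta}(\mathcal E+\mathcal K))$. The untruncated quadratic terms contribute
$$O\big(s^{1+\alpha}\mathcal E^{1/2}+s^\alpha\mathcal E^{1/4}\mathcal K^{1/2}\big).$$
This is acceptable by Young's inequality, since $2+2\alpha<3$.

It remains to differentiate $U_s'$ at $\bar\phi=\vartheta(\phi)$ in the direction $\psi h+\vartheta'(\phi)\Gamma$, where $h=\vartheta'(\phi)\phi$. Note that $|h|\lesssim\min(s^\nu,|\phi|)$ and $|\nabla_yh|\lesssim|\nabla_y\phi|$.

If $m\le j$, then $d(j,m)+2m\nu\le3-j\eta$. By (5.1) and (7.3), these terms contribute $O(s^3+s^{2-\nu}\mathcal K^{1/2})$, which is acceptable.

If $m=j+1$, we use Remark 5.1. Split $\bar\phi$ and $\psi h$ into low and high parts with the multiplier $\rho_{cs}$, and count $\vartheta'(\phi)\Gamma$ as high. Then
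$$|(\psi h)^{\rm lo}|\lesssim s^\nu\psi,\qquad\|\bar\phi^{\rm hi}\|_\psi+\big\|\big((\psi h)^{\rm hi}+\vartheta'(\phi)\Gamma\big)/\psi\big\|_\psi\lesssim s^{-1}(\mathcal K+\mathcal Q)^{1/2}.$$
By Remark 5.1 (ii), every nonzero term has two high factors. We apply Cauchy–Schwarz to these two and bound the others pointwise. By Remark 5.1 (i), we can move the weight $\psi$ along the edges of the tree. The contribution is at most
$$s^{d(j,j+1)+2j\nu-2+}(\mathcal K+\mathcal Q)=s^{-j\eta+}(\mathcal K+\mathcal Q).$$
This proves (7.5).

*Step 3: Moments.* Let $\mathcal S=s^3+\mathcal Y+\mathcal K$. We have $\operatorname{div}\xi\lesssim s^3$ and $\psi,\psi_0\lesssim L^3$. On the event (7.4),
$$|D\mathcal S\,\xi|=\Big|4\int\psi_0\phi^3(\psi\phi+\Gamma)+2\int\psi\nabla_yv\cdot\nabla_y\rho_{4s}^2(\psi v)\Big|\lesssim L^3(s^3+\mathcal E+\mathcal K).$$
Integration by parts with respect to $\widetilde\mu_s$ gives
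$$\mathbb E[(D\widetilde H\,\xi)\mathcal S^k]=\mathbb E[(\operatorname{div}\xi)\mathcal S^k]+k\,\mathbb E[\mathcal S^{k-1}D\mathcal S\,\xi].$$

Assume that (7.4) fails with probability $O(e^{-s^{c_1}})$, and let $k\le s^{c_2}$ with $c_2$ small. By (7.1) and Cauchy–Schwarz, the event of failure contributes at most $s^{C(k+1)}e^{-s^{c_1}/2}\le1$. Since $kL^3\ll s^3$, the terms involving $\mathcal E+\mathcal K$ on the right are absorbed by (7.5). We obtain
$$\mathbb E\mathcal S^{k+1}\le Cs^3\,\mathbb E\mathcal S^k.$$
Thus $\mathcal S\lesssim s^3$ outside a set of measure $e^{-s^c}$.

We apply this to the translates of the weights by a grid of mesh $1/L$. Since $\phi$ and $v$ are band-limited, the weighted Bernstein inequality gives

$$\|\phi\|_\infty^4\lesssim(s/L)^3s^3,\qquad\|v-\phi\|_\infty^2\lesssim sL^{\alpha-3}s^3\tag{7.6}$$

outside a set of measure $O(e^{-s^c})$.

*Step 4: Iteration.* We start with $L=1$. The first bound in (7.6) implies (7.4) with $L$ replaced by $\min(Ls^\delta,L_*)$, because $7/4+2\delta<2-\alpha/2$. After boundedly many steps, we reach $L=L_*$. There, (7.6) gives $\|v\|_\infty\lesssim s^{3/2}L_*^{-3/4}=s^{\nu_0}$. ∎

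*Proof of Proposition 3.1.* Let $s\le N/2$ be large. Let $\mathcal O_s$ be the set of $u$ with $\|\rho_{s'}T_{s,s'}u\|_\infty\le(s')^\nu$ for all $s'\in[s,2s]$.

By (2.4), the flow moves such points by $O(s^{\nu-\eta+})$ in $L^\infty$. We combine Lemma 7.1 with a continuity argument, forwards from $s$ and backwards from $2s$. This gives
$$\widetilde\mu_s(\mathcal O_s),\ \widetilde\mu_{2s}(T_{s,2s}\mathcal O_s)\ge1-Ce^{-s^c}.$$
By (2.3) and (2.4), the pull-back of $\widetilde\mu_{2s}$ to $\mathcal O_s$ has a density with respect to $\widetilde\mu_s$ which is constant up to a factor $1+O(s^{-99})$. The last display determines the constant, so the density is $1+O(s^{-99})$.

For large dyadic $M\le N$, let
$$\mathcal G=\{\|\rho_{4M}u\|_\infty\le CM^{\nu_0},\ \|(1-\rho_{4M})u\|_{\mathcal C^{-1/2-\kappa}}\le1\}.$$
The modes above $M$ are Gaussian under $\widetilde\mu_M$. Hence $\widetilde\mu_M(\mathcal G^c)\lesssim e^{-M^c}$.

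We use (2.4) with $B\sim M^{\nu_0}+s^{1/2+\kappa}$. A continuity argument gives $\|T_{M,s}u-u\|_\infty\le M^{\nu_0}$ for all $u\in\mathcal G$ and $s\le N$. In particular, $T_{M,s}\mathcal G\subset\mathcal O_s$. It follows that
$$\widetilde\mu_{2s}((T_{M,2s}\mathcal G)^c)\le(1+Cs^{-99})\,\widetilde\mu_s((T_{M,s}\mathcal G)^c)+Ce^{-s^c}.$$
Iterating, we obtain $\mu_N(\|u\|_{\mathcal C^{-1/2-\kappa}}>CM^{\nu_0})\lesssim e^{-M^c}$.

This proves the proposition for $A\le N^{C'}$, with any fixed $C'$. For larger $A$, it follows from (7.1) and Gaussian tails. ∎

## 8. The Gibbs measure

*Proof of Theorem 1.1. Convergence.* The measures $\mu_N$ are tight on $E$ by Proposition 3.1. If $F$ is bounded, continuous, and supported in $\mathcal B_A$, then
$$\int F\,d\mu_N=\mathfrak z_N\int_{\mathcal B_{2A}}F(T_Nx)e^{-R_N(x)}d\gamma(x).$$
By (2.5), the constants $\mathfrak z_N$ are bounded. The integrals on the right converge by Section 2.1.

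On $\mathcal B_A$, every subsequential limit is therefore a multiple of $(T_\infty)_\#(e^{-R_\infty}\gamma)$, where $T_\infty=\lim T_N$ and $R_\infty=\lim R_N$. Two limits are thus proportional on every large ball, and hence equal.

*Singularity.* As in [BG], we use a quartic statistic. Let $P_K=\rho_{2K}-\rho_K$ and $\Xi_K(u)=\int:\!(P_Ku)^4\!:$, with Wick ordering relative to $\gamma$. Under $\gamma$, this variable has mean zero and variance $O(K)$.

Let $u=T_\infty x\in\mathcal B_A$ and $W_K=P_K\int w_s^1(x)\,ds$. By (2.2), (5.1), and $\|T_sx-x\|_\infty\lesssim1$,
$$\|W_K\|_\infty\lesssim K^{\alpha-1/2+7\kappa},\qquad\|P_Ku-P_Kx-W_K\|_\infty\lesssim K^{\alpha-1+11\kappa}.$$
Consequently,
$$\Xi_K(u)=\Xi_K(x)+4\int:\!(P_Kx)^3\!:W_K+O(K^{1/2+\alpha+20\kappa}).$$
By the Gaussian Poincaré inequality, the middle term has standard deviation $O(K^{1/2+\alpha+20\kappa})$ under $\gamma$. By Wick's theorem and symmetrization, its mean is $-\mathfrak c_K$, where
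$$\mathfrak c_K=6g\sum_{n_1+\dots+n_4=0}\widehat V_S\prod_{i=1}^4\frac{P_K(n_i)}{\langle n_i\rangle^2}\sim K^{1+\alpha}.$$
The law of $x$ is absolutely continuous with respect to $\gamma$, and $A$ is arbitrary. Hence $\Xi_K/\mathfrak c_K\to-1$ in $\mu$-probability. Since $\Xi_K/\mathfrak c_K\to0$ in $\gamma$-probability, the two measures are singular.

*Non-Gaussianity.* The measure $\mu$ is even and translation invariant. If it were Gaussian, the convergence of the quartic polynomials $\Xi_K/\mathfrak c_K$ would also hold in $L^1(\mu)$. But then $\mathbb E\,\Xi_K=3(\mathbb E:\!(P_Ku)^2\!:)^2\ge0$, which is a contradiction. ∎

*Proof of Theorem 1.3.* Now $\alpha\ge1/2$. Let $\mathfrak m=\mathcal M_N(0)\sim N^{1+\alpha}$. On $\mathcal F_N$, consider the law of $\sqrt{\mathfrak m}+\delta\xi$, where $\xi$ is the free field and $\delta>0$ is a small constant independent of $g$.

Its relative entropy with respect to $\gamma$ is at most $C_\delta N^3+\mathfrak m/2$. Under this law,
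$$\mathbb E\,U_N(\rho_Nu)\le g\big(\tfrac14-1+C\delta^2+o(1)\big)\mathfrak m^2\le-\tfrac12g\,\mathfrak m^2.$$
The Gibbs variational principle therefore gives
$$\log Z_N\ge cgN^{2+2\alpha}-CN^3$$
for large $N$, with $c$ and $C$ independent of $g$. Under either hypothesis of the theorem, $\log Z_N\gtrsim N^{2+2\alpha}$.

On a bounded subset of $H^{-1/2-\kappa}$, we have $\|\rho_Nu\|_2^2\lesssim N^{1+2\kappa}$. The quartic term is nonnegative, so $-U_N(\rho_Nu)\lesssim N^{2+\alpha+2\kappa}$ on this set. Since $2\kappa<\alpha$, its $\mu_N$-measure tends to zero. ∎

## References

[BG] N. Barashkov, M. Gubinelli, *The $\Phi^4_3$ measure via Girsanov's theorem*, Electron. J. Probab. 26 (2021).

[Bo] J. Bourgain, *Periodic nonlinear Schrödinger equation and invariant measures*, Comm. Math. Phys. 166 (1994).

[B1] B. Bringmann, *Invariant Gibbs measures for the three-dimensional wave equation with a Hartree nonlinearity I: Measures*, arXiv:2009.04609.

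[B2] B. Bringmann, *Invariant Gibbs measures for the three-dimensional wave equation with a Hartree nonlinearity II: Dynamics*, arXiv:2009.04616.

[BDNY] B. Bringmann, Y. Deng, A. Nahmod, H. Yue, *Invariant Gibbs measures for the three dimensional cubic nonlinear wave equation*, Invent. Math. 236 (2024).

[CG] K. Chouk, M. Gubinelli, *Nonlinear PDEs with modulated dispersion I*, Comm. Partial Differential Equations 40 (2015).

[DNY] Y. Deng, A. Nahmod, H. Yue, *Random tensors, propagation of randomness, and nonlinear dispersive equations*, Invent. Math. 228 (2022).

[DGR] P. Duch, M. Gubinelli, P. Rinaldi, *Parabolic stochastic quantisation of the fractional $\Phi^4_3$ model in the full subcritical regime*, arXiv:2303.18112.

[GKO] M. Gubinelli, H. Koch, T. Oh, *Paracontrolled approach to the three-dimensional stochastic nonlinear wave equation with quadratic nonlinearity*, J. Eur. Math. Soc. 26 (2024).

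[GP] M. Gubinelli, N. Perkowski, *The infinitesimal generator of the stochastic Burgers equation*, Probab. Theory Related Fields 178 (2020).

[KKS] G. Keller, C. Kopper, M. Salmhofer, *Perturbative renormalization and effective Lagrangians in $\Phi^4_4$*, Helv. Phys. Acta 65 (1992).

[L] R. Liu, *Weak universality of global dynamics for the fractional hyperbolic $\Phi^4_3$-model*, arXiv:2610.15135.

[LTW] R. Liu, N. Tzvetkov, Y. Wang, *Existence, uniqueness, and universality of global dynamics for the fractional hyperbolic $\Phi^4_3$-model*, arXiv:2311.00543.

[N] D. Nualart, *The Malliavin Calculus and Related Topics*, 2nd ed., Springer, 2006.

[OOT] T. Oh, M. Okamoto, L. Tolomeo, *Focusing $\Phi^4_3$-model with a Hartree-type nonlinearity*, arXiv:2009.03251.

[P] J. Polchinski, *Renormalization and effective Lagrangians*, Nuclear Phys. B 231 (1984).

[Sh] Y. Shenfeld, *Exact renormalization groups and transportation of measures*, arXiv:2205.01642.

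[Si] A. Sikora, *Riesz transform, Gaussian bounds and the method of wave equation*, Math. Z. 247 (2004).

[W] F. Wegner, *Some invariance properties of the renormalization group*, J. Phys. C 7 (1974).
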